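\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{question}[equation]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Mod}{Mod}

\title{On Analytically One-Dimensional Planes and Loewner Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 30L99, 46E36; Secondary: 30L10, 31C25, 28A80, 60J60}
\keywords{Poincar\'e inequality, analytic dimension, Loewner space, quasisymmetry, martingale dimension, heat kernel estimates.}

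\begin{document}

\begin{abstract}
We answer a question of Kleiner and Schioppa by constructing a metric plane with a doubling measure and a $1$-Poincar\'e inequality whose analytic dimension, in the sense of Cheeger, is one. This plane is quasisymmetric to the Euclidean plane. The same method shows that, for every $n\geq 3$ and every real number $Q>n$, each closed smooth $n$-manifold carries an Ahlfors $Q$-regular Loewner metric. Together with a theorem of Bonk and Kleiner, this determines the possible Hausdorff dimensions of Loewner spheres. As an application, for all $1\leq k\leq n$ we obtain a diffusion on a topological $\R^n$ with Gaussian heat kernel estimates and martingale dimension $k$. The main step is a Poincar\'e inequality which involves only one partial derivative. It is proved by rerouting flux through a hierarchy of boxes.
\end{abstract}

\maketitle

\section{Introduction}

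\subsection{Main results}
Eriksson-Bique \cite{EB} recently proved that volume doubling, a Poincar\'e inequality and an upper capacity bound characterize the parabolic Harnack inequality. He deduced that a diffusion with these properties has finite martingale dimension. The model for this is Cheeger's theorem \cite{Ch}: a complete doubling space with a Poincar\'e inequality, a \emph{PI space}, has a measurable cotangent bundle of finite rank. This rank is its \emph{analytic dimension}. Strong upper bounds for both dimensions are now available \cite{EBM,CM}. Much less is known about lower bounds, or about the restrictions that topology places on a PI space.

Kleiner and Schioppa \cite{KS} constructed PI spaces of analytic dimension one and arbitrary topological dimension. Their spaces are not manifolds, and they asked whether a PI space homeomorphic to $\R^2$ can have analytic dimension one. David and Eriksson-Bique \cite{DEB} studied the stronger form of the question, in which the space must be quasisymmetric to $\R^2$. The problem is recorded as open in \cite{AEB}. We answer both forms positively.

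\begin{theorem}\label{thm:plane}
Let $1\leq k\leq n$. There are a complete geodesic metric $\theta$ on $\R^n$, inducing the usual topology, and a doubling measure $\mu$ such that $(\R^n,\theta,\mu)$ satisfies the $1$-Poincar\'e inequality and has analytic dimension $k$. For $n=2$ and $k=1$, the space can be chosen quasisymmetric to the Euclidean plane.
\end{theorem}

For quasiconformal geometry the most important PI spaces are the \emph{$Q$-Loewner spaces} of Heinonen and Koskela \cite{HK}: those which are Ahlfors $Q$-regular and satisfy the $Q$-Poincar\'e inequality. In dimension two they are rigid. Bonk and Kleiner \cite[Theorem 1.2]{BK} proved that a $Q$-Loewner space homeomorphic to $S^2$ has $Q=2$ and is quasisymmetric to the round sphere. In higher dimensions there are sub-Riemannian examples, but we know of no earlier Loewner manifold of non-integer Hausdorff dimension. It turns out that every value above the topological dimension occurs.

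\begin{theorem}\label{thm:loewner}
Let $n\geq 3$, let $Q>n$ be real and let $p>\frac{Q-1}{n-1}$. Let $Y$ be $\R^n$ or a closed connected smooth $n$-manifold. Then $Y$ carries a complete geodesic metric, inducing its topology, which is Ahlfors $Q$-regular, satisfies the $p$-Poincar\'e inequality and has analytic dimension one. In particular, taking $p=Q$, $Y$ is homeomorphic to a $Q$-Loewner space.
\end{theorem}

\begin{corollary}\label{cor:spheres}
Let $n\geq 2$. There is a $Q$-Loewner space homeomorphic to $S^n$ if and only if $Q=n$, or $n\geq 3$ and $Q>n$.
\end{corollary}

For diffusions, the consequence is that even Gaussian bounds on a manifold give no lower bound for the martingale dimension.

\begin{theorem}\label{thm:diffusion}
The space $(\R^n,\theta,\mu)$ of Theorem \ref{thm:plane} carries a strongly local regular Dirichlet form of martingale dimension $k$, which satisfies the parabolic Harnack inequality and the estimates
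\[
\frac{C^{-1}}{\mu(B(x,\sqrt t))}e^{-C\theta(x,x')^2/t}\leq p_t(x,x')\leq \frac{C}{\mu(B(x,\sqrt t))}e^{-\theta(x,x')^2/(Ct)}.
\]
If $n\geq 3$ and $n<Q<2n-1$, there is also such a form of martingale dimension one on an Ahlfors $Q$-regular space homeomorphic to $\R^n$.
\end{theorem}

Our method does not reach $p=1$ in Theorem \ref{thm:loewner}, and we make no claim about group actions on the examples. This leaves the following open.

\begin{question}
Let $Q>n\geq 3$ be a non-integer. Is there an Ahlfors $Q$-regular metric on $S^n$ with a $1$-Poincar\'e inequality? Can the boundary of a hyperbolic group be quasisymmetric to a $Q$-Loewner $n$-sphere?
\end{question}

\subsection{Background on examples of PI spaces}
The known examples fall roughly into two groups. The first contains Riemannian and sub-Riemannian manifolds and the generalized manifolds of Semmes \cite{Se}. The second contains the boundaries of Fuchsian buildings \cite{BP}, Laakso spaces \cite{La}, the inverse limits of \cite{CK,KS} and the thin carpets of \cite{CEB}. Spaces in the second group can have analytic dimension one and non-integer Hausdorff dimension, but they branch or have holes at every scale. For planes, David and Kleiner \cite{DK} showed that two independent Alberti representations force $2$-rectifiability, which left open the case of a single one. In \cite{DEB} it is shown that an analytically one-dimensional plane would exist if a certain self-similar space attained its conformal dimension. Our construction is direct and does not use that space.

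Several of our ingredients are borrowed. Laakso \cite{La} joins parallel lines by wormholes at all scales, and Le Donne, Li and Rajala \cite{LLR} alter a metric by multiscale shortcuts. Building a metric from weights on a hierarchical partition is standard; see \cite{Ca,Ki}. The idea that dihedral symmetry makes a subdivision rule conformal is due to Cannon, Floyd and Parry \cite{CFP}, and we use it through a folding argument and a criterion of Bourdon and Kleiner \cite{BouK}. What we add is a replacement for wormholes which identifies no points, together with the estimate showing that it still yields a Poincar\'e inequality.

\subsection{Key proof ideas}
Write points of $\R^n$ as $(u,y_1,\dots,y_d)$ and call the $u$-direction horizontal. We subdivide $\R^n$ into a hierarchy of boxes, called tiles, and declare the diameter of a tile $T$ to be its horizontal length $\ell(T)$, whatever its other sides may be. Motion in the direction $y_j$ is then cheap in tiles that are narrow in $u$ and tall in $y_j$. We call these tiles \emph{gates}.

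The gates are staggered, and this has two effects. A path that stays near a level set of $u$ cannot remain in gates, so the metric does not collapse and the topology is unchanged. A flow, on the other hand, can zigzag horizontally from gate to gate. A flux in the direction $y_j$ can therefore be replaced by a horizontal flux plus a smaller flux in the direction $y_j$ through the gates. Repeating this at every scale leaves only horizontal flux. The result is the following lemma, whose terms are defined in Section \ref{sec:tiles}.

\begin{lemma}\label{lem:main}
Consider a $p$-tile system with chain metric $\theta$ and measure $\mu$. There are constants $C,\Lambda\geq1$ with the following property. Let $P$ be $\R^n$ or a tile, and let $f:P\to\R$ be $\theta$-Lipschitz. Then, for all $x\in P$ and $r>0$,
\begin{equation}\label{eq:mainPI}
\inf_{a\in\R}\|f-a\|_{L^p(B(x,r)\cap P)}\leq Cr\,\|\partial_u f\|_{L^p(B(x,\Lambda r)\cap P)}.
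\end{equation}
Moreover, for every tile $T\subset P$ and every face $F$ of $T$,
\begin{equation}\label{eq:trace}
|f_F-f_T|\leq C\ell(T)\mu(T)^{-1/p}\|\partial_u f\|_{L^p(T)}.
\end{equation}
\end{lemma}

Since only $\partial_u f$ appears in \eqref{eq:mainPI}, the analytic dimension is one. The functions $y_j$ do not contradict the inequality, because they are not $\theta$-Lipschitz.

Ahlfors regularity asks that every tile have volume about $\ell(T)^Q$. A gate that is tall in one direction must then be short in another, and this is where Theorem \ref{thm:loewner} uses $n\geq3$. In the plane we give up Ahlfors regularity. We use the freedom gained to obtain $p=1$ and to give the subdivision all the symmetries of the square.

\subsection{Outline}
Section \ref{sec:tiles} introduces tile systems and their metrics. Section \ref{sec:proofs} constructs the examples and derives the main theorems from Lemma \ref{lem:main}. That lemma is proved in Section \ref{sec:flux}.

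\subsection*{Basic Notation}
Balls $B(x,r)$ are open, and $f_E$ is the mean of $f$ over $E$. For a Lipschitz function $f$ on a metric space $(X,\theta)$, we put $\Lip f(x)=\limsup_{x'\to x}|f(x')-f(x)|/\theta(x,x')$. The \emph{$p$-Poincar\'e inequality} is the estimate
\[
\inf_{a\in\R}\|f-a\|_{L^p(B(x,r))}\leq Cr\|\Lip f\|_{L^p(B(x,\Lambda r))}
\]
for all balls and all Lipschitz $f$. In a complete doubling space it is equivalent to the usual version with upper gradients \cite{Ke}, and it makes the metric bi-Lipschitz equivalent to a geodesic one \cite[Chapter 8]{HKST}. All our conclusions are bi-Lipschitz invariant, so we do not check geodesicity again.

A Lipschitz map $\phi:X\to\R^k$ is a \emph{global chart} if, for every Lipschitz $f$ and almost every $x$, there is a unique $\alpha\in\R^k$ with $\Lip(f-\alpha\cdot\phi)(x)=0$. A PI space with such a chart has analytic dimension $k$.

Throughout, $p\in[1,\infty)$ and $q\in(1,\infty]$ are conjugate exponents. The constants implicit in $\lesssim$ and $\approx$ depend only on the data of the tile system under consideration.

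\section{Tile systems}\label{sec:tiles}

\subsection{Axioms and basic properties}
Let $n=d+1\geq2$. A \emph{box} is a product $T=I\times J_1\times\dots\times J_d$ of non-degenerate compact intervals, its \emph{sides}. We write $\ell(T)=|I|$. Fix doubling measures $\nu_1,\dots,\nu_d$ on $\R$ and put
\[
\mu=du\times\nu_1\times\dots\times\nu_d,\qquad a_j(T)=\nu_j(J_j).
\]
A face of a box carries the product of the measures on its $n-1$ sides. Let $v_j=v_j(y_j)$ be a distribution function of $\nu_j$, so that $\mu$ is Lebesgue measure in the coordinates $(u,v)$, and let $\partial_j=\partial/\partial v_j$.

A \emph{$j$-weight} on $T$ is a bounded Borel function $\psi$ which is independent of $u$ and uniformly Lipschitz in $v_j$. Its norm is
\[
\|\psi\|_T=\sup_T|\psi|+a_j(T)\|\partial_j\psi\|_{L^\infty(T)}.
\]
This norm is submultiplicative and does not increase on restriction to a smaller box. Given $c_0\in(0,1]$, we also attach to $T$ the following norm on vectors $\xi=(\xi_0,\dots,\xi_d)$:
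\[
N_T(\xi)=\max\Big\{|\xi_0|,\ c_0\,\ell(T)\max_{1\leq j\leq d}\frac{|\xi_j|}{|J_j|}\Big\}.
\]
The $N_T$-diameter of $T$ is $\ell(T)$.

\begin{definition}\label{def:tiles}
Consider a family of boxes, called \emph{tiles}, each of which is subdivided into finitely many tiles, its \emph{children}. Assume that there are tiles $T_0\subset T_{-1}\subset\cdots$ with union $\R^n$, each a child of the next, that $T_0=[0,1]^n$, and that every tile descends from one of these. The family is a \emph{$p$-tile system} if the following hold for some power of two $m\geq2$, some constants $A$ and $c_0$, and some positive numbers $(b_k)_{k\in\Z}$ with $1\leq b_k/b_{k+1}\leq A$.
\begin{enumerate}[(T1)]
\item \textbf{Bounded geometry:} Each side of a child is a dyadic subinterval of the corresponding side of its parent, of relative length in $[1/A,1/2]$. Each tile has $\ell(T)=m^{-k}$ for an integer $k$, its \emph{generation}.
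\item \textbf{Standard boundary:} For $T$ of generation $k$, write $|J_j(T)|=\lambda_j(T)b_k$. If a child $S$ meets $\partial T$, then $\lambda_j(S)=\lambda_j(T)$ for all $j$.
\item \textbf{No shortcuts:} Let $z_0,\dots,z_N\in T$ with $z_0,z_N\in\partial T$, and let $z_{i-1},z_i$ lie in a child $S_i$ of $T$ for each $i$. Then
\[
\sum_{i=1}^N N_{S_i}(z_i-z_{i-1})\geq N_T(z_N-z_0).
\]
\item \textbf{Gates:} For every tile $T$ and every $j$ there is a Borel function $h:T\to[-A,A]$ with these properties.
\begin{enumerate}[(a)]
\item It is $A/a_j(T)$-Lipschitz in $v_j$, and it is a $j$-weight on each child.
\item It equals $1$ on the two faces of $T$ normal to $y_j$, and it has mean $1$ on each horizontal segment $I\times\{y\}$.
\item Summing over the children $S$ of $T$,
\[
\Big(\sum_S\kappa_S^q\,\frac{\mu(S)}{\mu(T)}\Big)^{1/q}\leq\frac12,\qquad\text{where }\ \kappa_S=\|h\|_S\,\frac{\ell(S)}{\ell(T)}\,\frac{a_j(T)}{a_j(S)}.
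\]
For $q=\infty$ this means $\max_S\kappa_S\leq 1/2$.
\end{enumerate}
\end{enumerate}
In (T4) we disregard the null set of lines in the direction $y_j$ which run along the boundary of a child.
\end{definition}

By H\"older's inequality, a $p$-tile system is also a tile system for every larger exponent. Axiom (T4) is used only in Section \ref{sec:flux}.

A \emph{$k$-tile} is a maximal tile of generation at least $k$. The $k$-tiles form a locally finite cover of $\R^n$ with disjoint interiors, and they satisfy $m^{-k}/A\leq\ell(T)\leq m^{-k}$. The \emph{star} $\st_k(T)$ of a $k$-tile is the union of the $k$-tiles that meet it.

\begin{lemma}\label{lem:neighbors}
Intersecting $k$-tiles have comparable sides and comparable measures, and each $k$-tile meets boundedly many others. There is $\varepsilon>0$ with the following property. If $T^*$ is obtained from a $k$-tile $T$ by extending each side at both ends by $\varepsilon$ times its length, then $T^*\subset\st_k(T)$.
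\end{lemma}

\begin{proof}
Let $S\neq T$ be $k$-tiles with a common point $x$. Let $P$ be the smallest tile containing both, and let $S_1\neq T_1$ be the children of $P$ containing them. Then $x\in\partial S_1$, so $x$ lies on the boundary of every tile between $S$ and $S_1$. By (T2), $\lambda_j(S)=\lambda_j(S_1)$, and likewise $\lambda_j(T)=\lambda_j(T_1)$. By (T1), both numbers are comparable to $\lambda_j(P)$. The generations of $S$ and $T$ differ by a bounded amount, so their sides are comparable. The other two assertions of the first sentence follow, since the $\nu_j$ are doubling and $k$-tiles have disjoint interiors.

Choose a power of two $\varepsilon$ so that every $k$-tile meeting $T$ has sides at least $\varepsilon$ times those of $T$. Any two tiles are dyadic boxes in a common ancestor. Hence each such $k$-tile is a union of cells of the grid which is aligned with $T$ and has sides $\varepsilon$ times those of $T$. A cell contained in $T^*$ meets $T$ at some point $x$, and some $k$-tile containing $x$ meets the interior of the cell. That tile meets $T$ and therefore contains the cell.
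\end{proof}

\subsection{The chain metric}
A \emph{chain} from $x$ to $x'$ is a sequence of tiles $S_1,\dots,S_N$, of any generations, with $x\in S_1$, $x'\in S_N$ and $S_i\cap S_{i+1}\neq\emptyset$. Its length is $\sum_i\ell(S_i)$. Let $\theta(x,x')$ be the infimum of these lengths.

\begin{lemma}\label{lem:metric}
There is $c\in(0,1]$ such that the following hold.
\begin{enumerate}[(i)]
\item Let $T\ni x$ and $T'\ni x'$ be $k$-tiles. If they meet, then $\theta(x,x')\leq2m^{-k}$. If they do not, then $\theta(x,x')\geq cm^{-k}$.
\item The function $\theta$ is a proper metric inducing the usual topology. The measure $\mu$ is doubling, and $\mu(B(x,m^{-k}))\approx\mu(T)$ for each $k$-tile $T\ni x$.
\item For $x=(u,y)$ and $x'=(u',y')$ we have $|u-u'|\leq\theta(x,x')$. If $y=y'$, then also $\theta(x,x')\lesssim|u-u'|$.
\item For $x=(u,y)$ and $r>0$ there is a box $J\subset\R^d$ with
\[
B(x,r)\subset(u-r,u+r)\times J\subset B(x,Cr).
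\]
Each tile $T$ contains a ball of radius comparable to $\ell(T)$ about its center.
\item For points of a tile $P$, allowing only chains of tiles contained in $P$ changes $\theta$ by at most a constant factor.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{The lower bound in (i).} We construct a function that separates $x$ from $x'$ and oscillates little on every tile. For $z\in\R^n$, let $D(z)$ be the maximum, over the $n$ coordinates, of the distance from that coordinate of $z$ to the corresponding side of $T$, divided by the length of this side. Put
\[
F_0=cm^{-k}\max\{0,1-D/\varepsilon\}.
\]
Then $F_0=cm^{-k}$ on $T$. It vanishes outside the interior of $T^*$, hence on every $k$-tile disjoint from $T$. By Lemma \ref{lem:neighbors}, if $c$ is small then $F_0$ is $1$-Lipschitz for $N_S$ on every $k$-tile $S$.

Let $\cP_0$ be the set of $k$-tiles, and let $\cP_{i+1}$ consist of the children of the tiles in $\cP_i$. Suppose that $F_i$ is $1$-Lipschitz for $N_S$ on each $S\in\cP_i$. On such an $S$, let $d_S$ be the infimum of the sums in (T3), taken over sequences joining two arbitrary points of $S$. By (T3), $F_i|_{\partial S}$ is $1$-Lipschitz for $d_S$. Extend it to $S$ by McShane's formula for $d_S$, and truncate the extension so that its values lie in the interval $F_i(S)$. Boundary values are unchanged, so these extensions define a function $F_{i+1}$ on $\R^n$. It is $1$-Lipschitz for $N_{S'}$ on each $S'\in\cP_{i+1}$.

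By construction, $F_{i'}(S)\subset F_i(S)$ whenever $S\in\cP_i$ and $i'\geq i$. Thus $F_{i'}$ oscillates by at most $\ell(S)$ on $S$, and $F_{i'}(x)-F_{i'}(x')=cm^{-k}$. Every tile in a chain of length less than $cm^{-k}$ belongs to some $\cP_i$. Taking $i'$ large shows that no such chain joins $x$ to $x'$.

\textbf{The other claims.} The upper bound in (i) is clear. Hence, for a $k$-tile $T\ni x$,
\[
B(x,cm^{-k})\subset\st_k(T)\subset B(x,3m^{-k}).
\]
These stars are compact Euclidean neighborhoods of $x$ which shrink to $x$ as $k\to\infty$. Together with Lemma \ref{lem:neighbors} and (T1), this gives (ii).

The first inequality in (iii) is immediate. For the second, if $y=y'$ and $|u-u'|\leq\varepsilon m^{-k}/A$, then $x'\in T^*$ and so $\theta(x,x')\leq 2m^{-k}$.

For (iv), choose $k$ with $r\leq cm^{-k}\lesssim r$. The star of $T$ lies in a box centered at $x$ whose sides are a fixed large multiple of those of $T$. By (T1), this box lies in $P^*$ for an ancestor $P$ of $T$ a bounded number of steps up, and $P^*\subset B(x,3\ell(P))$. This gives the first claim. Similarly, a bounded number of generations below a given tile, the star around its center lies in its interior.

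For (v), suppose that $\theta(x,x')<cm^{-k}$, where $k$ is at least the generation of $P$. By (i), any $k$-tiles in $P$ containing $x$ and $x'$ meet. If there is no such $k$, use the chain consisting of $P$ alone.
\end{proof}

By (iii), a $\theta$-Lipschitz function $f$ is Lipschitz on horizontal lines. So $\partial_uf$ exists $\mu$-almost everywhere, and $|\partial_uf|\lesssim\Lip f$.

\subsection{Poincar\'e inequality and charts}
The following standard observation converts Lemma \ref{lem:main} into a statement about analytic dimension.

\begin{lemma}\label{lem:chart}
Let $(X,\theta,\mu)$ be a complete doubling space. Let $\phi:X\to\R^k$ be Lipschitz, with $\Lip(\alpha\cdot\phi)>0$ everywhere for all $\alpha\neq0$. Let $D$ be a linear map from Lipschitz functions to $L^\infty(\mu;\R^k)$ with $D(\alpha\cdot\phi)=\alpha$ and $|Df|\lesssim\Lip f$. Assume that, for all balls and all Lipschitz $f$,
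\begin{equation}\label{eq:PID}
\inf_{a\in\R}\|f-a\|_{L^p(B(x,r))}\lesssim r\|Df\|_{L^p(B(x,\Lambda r))}.
\end{equation}
Then $X$ satisfies the $p$-Poincar\'e inequality and $\phi$ is a global chart.
\end{lemma}

\begin{proof}
The first claim is clear. Let $x$ be a Lebesgue point of the bounded function $Df$, and put $g=f-Df(x)\cdot\phi$. By \eqref{eq:PID}, the mean oscillation of $g$ on $B(x,2r)$ is $o(r)$. As $g$ is Lipschitz and $\mu$ is doubling, its oscillation on $B(x,r)$ is also $o(r)$. Thus $\Lip g(x)=0$. Uniqueness follows from the assumption on $\phi$.
\end{proof}

In particular, every $p$-tile system makes $\R^n$ a PI space with global chart $u$.

We next pass to closed manifolds. Write $K=T_0$. A \emph{folded manifold} is a closed connected $n$-manifold $Y$, together with a continuous map $\pi:Y\to K$ and a finite cover by closed \emph{chambers}, such that:
\begin{itemize}
\item $\pi$ maps each chamber homeomorphically onto $K$, and distinct chambers meet only over $\partial K$;
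\item any two chambers containing a point $z$ are joined by a sequence of chambers in which consecutive members share a copy of a face of $K$ containing $z$.
\end{itemize}
The double of $K$ along its boundary is an example. Every closed connected smooth $n$-manifold is also one. Indeed, take the barycentric subdivision of a smooth triangulation. Labelling each vertex by the dimension of the simplex it comes from gives a non-degenerate simplicial map onto $\{t\in\R^n:t_i\geq0,\ \|t\|_1\leq1\}$. Compose it with the homeomorphism $t\mapsto t\|t\|_1/\|t\|_\infty$ onto $K$, which takes each facet of the simplex to a union of faces of $K$.

Copy the tiles of $K$ and the measure $\mu$ to every chamber. Call the resulting measure $\mu_Y$, and let $\theta_Y$ be the chain metric defined by these tiles.

\begin{lemma}\label{lem:folded}
The function $\theta_Y$ is a metric inducing the topology of $Y$, and $\mu_Y(B(x,r))\approx\mu(B(\pi x,r))$ for $r\lesssim1$. The space $(Y,\theta_Y,\mu_Y)$ satisfies the $p$-Poincar\'e inequality, and $u\circ\pi$ is a global chart. The constants may depend on $Y$.
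\end{lemma}

\begin{proof}
Chains project to chains, so $\theta(\pi x,\pi x')\leq\theta_Y(x,x')$. Within one chamber the reverse inequality holds up to a constant, by Lemma \ref{lem:metric}(v). A short chain from $x$ is a connected subset of the preimage of a small neighborhood of $\pi x$. Since $\pi$ has finite fibers, it cannot reach another point of the fiber of $x$. So $\theta_Y$ is a continuous metric on the compact space $Y$, and it induces its topology.

Let $B=B(x,r)$, and let $\mathcal C$ be the set of chambers that meet $B$. For $L\geq1$, let $B_L$ be the union of the copies of $B(\pi x,Lr)\cap K$ in the chambers of $\mathcal C$. Then $B\subset B_1$ and $B_L\subset B(x,CLr)$. The set $B(\pi x,r)\cap K$ contains a tile through $\pi x$ with $\ell\approx r$. This gives the estimate for the measure.

Let $f$ be Lipschitz. In each chamber of $\mathcal C$, \eqref{eq:mainPI} controls the deviation of $f$ from a constant, and we must compare these constants. Following chains from $x$, we see that any two chambers of $\mathcal C$ are joined by a sequence in which consecutive chambers share a face through some point $z\in B$. Choose a tile $T\subset K$ containing $\pi z$ with $\ell(T)\approx r$. It has a face inside the shared face. Applying \eqref{eq:trace} in both chambers compares the means of $f$ over the two copies of $T$, and \eqref{eq:mainPI} on a larger ball compares these means with the two constants. There are finitely many chambers, so \eqref{eq:PID} holds with $D=\partial_u$. Lemma \ref{lem:chart} applies.
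\end{proof}

\section{Proof of Main Theorems}\label{sec:proofs}

We describe the subdivision of a tile $T$ in normalized coordinates, where $T=[0,1]^n$. In these coordinates put $e_j(S)=\ell(S)/|J_j(S)|$ for a child $S$. After division by $\ell(T)$, the norms become
\[
N_T(\xi)=\max\{|\xi_0|,c_0\max_j|\xi_j|\},\qquad N_S(\xi)=\max\{|\xi_0|,c_0\max_je_j(S)|\xi_j|\}.
\]

We regard a sequence in (T3) as a polygonal path and call the sum its length. This length is at least the variation of $u$ along the path. Hence a path violating (T3) has the following property:
\begin{equation}\label{eq:shortcut}
\text{its length is less than $c_0\tau$, where $\tau=|y_j(z_N)-y_j(z_0)|$ for some $j$.}
\end{equation}
In particular, $u$ varies by less than $c_0$ along it.

In both examples $T$ is first cut into a grid of \emph{cells}, and some cells are then cut further. We choose $T_{-i-1}$ of generation $-i-1$ so that $T_{-i}$ is one of its uncut cells and does not meet its boundary. These tiles then exhaust $\R^n$.

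\subsection{Proof of Theorem \ref{thm:loewner}}
Let $d=n-1\geq2$ and $\gamma=(Q-1)/d$, so that $1<\gamma<p$. Put $t=\lceil\gamma\rceil$, and fix a power of two $L\geq4d+1$. Let $m\geq L$ be a large power of two with $m^\gamma\geq16m$. Let $b_k$ be the power of two with
\[
m^{-\gamma k}\leq b_k<2m^{-\gamma k}.
\]
Each $\nu_j$ is Lebesgue measure.

\medskip\noindent\textbf{The subdivision.} Let $T$ have generation $k$, and put
\[
M=b_k/b_{k+1},\qquad \beta=b_{k+1}/b_{k+1+t}.
\]
These are powers of two with $8m\leq M\leq2m^\gamma$ and $\beta\geq m^t$. Cut $T$ into cells using $m$ equal parts in the direction $u$ and $M$ equal parts in each direction $y_j$.

For $1\leq s\leq2d$, let $U_s=[(2s-1)/L,2s/L]$. These intervals have distance at least $1/L$ from each other and from $\{0,1\}$. Divide each $y_j$-axis into $4m$ equal \emph{bands}, numbered $0,\dots,4m-1$. A cell is a \emph{$j$-gate} if it does not meet $\partial T$ and one of the following holds:
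\begin{itemize}
\item its $u$-side lies in $U_{2j-1}$, and the number of its $y_j$-band is not $3$ modulo $4$;
\item its $u$-side lies in $U_{2j}$, and the number of its $y_j$-band is not $1$ modulo $4$.
\end{itemize}
Cells which are not gates are children of $T$. A $j$-gate is left uncut in the direction $y_j$. It is cut into $m^t$ equal parts in the direction $u$, into $\beta^2$ equal parts in the direction $y_{j+1}$ (indices modulo $d$), and into $\beta$ equal parts in each remaining direction.

An uncut cell has the same numbers $\lambda_i$ as $T$. For a child in a $j$-gate, $\lambda_j$ is multiplied by $\beta$, $\lambda_{j+1}$ is divided by $\beta$, and the others are unchanged. Thus (T1) and (T2) hold, and every tile has $\prod_i\lambda_i=1$. Consequently
\begin{equation}\label{eq:volume}
\mu(T)=m^{-k}b_k^{\,d}\approx\ell(T)^Q.
\end{equation}
For an uncut cell, $e_i=M/m$ for all $i$. For a child in a $j$-gate, $e_j=M/m^{1+t}\leq2/m$, while $e_i\geq M/m$ for $i\neq j$.

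\medskip\noindent\textbf{No shortcuts.} Take $c_0=1/(2L)$, and suppose that a path satisfies \eqref{eq:shortcut}. It must use a child of a $j$-gate, since otherwise its length is at least $c_0(M/m)\tau$. Say this gate lies over $U_s$. As $u$ varies by less than $c_0$, the path meets no gate over any other interval, and it does not reach $u=0$ or $u=1$.

Suppose that $\tau\geq1/m$. Every fourth $y_j$-band is free of gates over $U_s$. These bands occupy length at least $\tau/8$ between $y_j(z_0)$ and $y_j(z_N)$. The path crosses them in uncut cells, so its length is at least $c_0(M/m)\tau/8\geq c_0\tau$.

Suppose that $\tau<1/m$. The path starts on a face normal to some $y_i$ and reaches a gate. So it crosses the layer of uncut cells along that face, which has thickness $1/M$. Its length is then at least $c_0/m>c_0\tau$. Both cases contradict \eqref{eq:shortcut}, which proves (T3).

\medskip\noindent\textbf{Gates.} Fix $j$. Let $\alpha(y_j)\in[0,1]$ be the continuous function which is $1$ on the bands numbered $1$ modulo $4$, is $0$ on those numbered $3$, rises affinely from $0$ to $1$ on those numbered $0$, and falls affinely on those numbered $2$. Where all $y_i$ lie in $[1/M,1-1/M]$, put
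\[
h=L\big(\alpha(y_j)\mathbf 1_{U_{2j-1}}(u)+(1-\alpha(y_j))\mathbf 1_{U_{2j}}(u)\big).
\]
Where some $y_i$ with $i\neq j$ lies outside this interval, put $h=1$. On the remaining two layers, interpolate affinely in $y_j$ to the value $1$ on the faces $y_j=0$ and $y_j=1$.

Conditions (a) and (b) of (T4) hold, and $\|h\|_S\leq2L$ for every child $S$. The function $h$ vanishes except on the $j$-gates and on the cells along the faces normal to the $y_i$. The latter have total relative volume at most $2d/M$. Since $\kappa_S=\|h\|_Se_j(S)$,
\[
\sum_S\kappa_S^q\frac{\mu(S)}{\mu(T)}\leq(2L)^q\Big(\frac{2d}{M}\Big(\frac Mm\Big)^q+\Big(\frac2m\Big)^q\Big).
\]
Now $M^{q-1}m^{-q}\leq 2^{q-1}m^{\gamma(q-1)-q}$, and the exponent is negative because $\gamma<p=q/(q-1)$. So (c) holds if $m$ is large.

We have constructed a $p$-tile system. By \eqref{eq:volume} and Lemma \ref{lem:metric}(ii), $\mu$ is Ahlfors $Q$-regular. Lemmas \ref{lem:main} and \ref{lem:chart} prove the theorem for $\R^n$, and Lemma \ref{lem:folded} proves it for closed manifolds. \qed

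\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Hausdorff dimension is at least topological dimension, so $Q\geq n$ is necessary. The case $Q>n=2$ is excluded by \cite[Theorem 1.2]{BK}. The round sphere gives $Q=n$, and Theorem \ref{thm:loewner} gives the remaining cases.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plane}: the Poincar\'e inequality}\label{sec:planar}
We start with $n=2$ and drop the index $j$. Let $m=256$ and $b_k=m^{-k}$.

\medskip\noindent\textbf{The subdivision.} Every tile is subdivided by the same rule. Cut it into $m\times m$ cells, and group these into a $16\times16$ array of square \emph{blocks}. For $1\leq i\leq16$ put $\bar\imath=\min\{i,17-i\}$. Call the block in column $i$ and row $l$ \emph{vertical} if
\[
\bar\imath\geq2\quad\text{and either}\quad \bar l=1\quad\text{or}\quad \bar\imath-\bar l\equiv1\text{ or }2\pmod 7.
\]
Call it \emph{horizontal} if the block in column $l$ and row $i$ is vertical. No block is both, and the diagonal blocks are neither. We use the following property, and its transpose for horizontal blocks.
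\begin{itemize}
\item[(V)] The first and last block columns contain no vertical block. For any two consecutive block rows, there is a column in which both blocks are vertical.
\end{itemize}
For rows with reduced indices $\bar l$ and $\bar l+1$, where $2\leq\bar l\leq7$, take $\bar\imath\in\{2,\dots,8\}$ congruent to $\bar l+2$ modulo $7$. For the reduced indices $1$ and $2$ take $\bar\imath=3$. For the two middle rows take $\bar\imath=2$.

Cells meeting $\partial T$ are left uncut. Every other cell of a vertical block is cut into $m$ equal vertical strips, and every other cell of a horizontal block into $m$ equal horizontal strips. The remaining cells are left uncut. Thus $e=1$ for uncut cells, $e=1/m$ for vertical strips and $e=m$ for horizontal strips. Axioms (T1) and (T2) hold, all sides are $m$-adic intervals in any ancestor, and the rule is invariant under the symmetries of the square.

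Let $\nu$ be the measure on $\R$ which divides the mass of each $m$-adic interval among its $m$ subintervals as follows. The first and last receive the fraction $1/4$ each, and the others receive $1/(2(m-2))$ each. The first and last fractions agree, so adjacent $m$-adic intervals of equal length have comparable mass. Hence $\nu$ is doubling.

\medskip\noindent\textbf{No shortcuts.} Take $c_0=1/64$. A path satisfying \eqref{eq:shortcut} must use a vertical strip. By (V), it therefore stays at distance greater than $1/16-1/64$ from the left and right sides of $T$. So it joins the bottom to the top, and it misses the first and last columns of cells. Its $u$-range lies in the interior of two consecutive block columns. By the transpose of (V), there is an inner block row in which both of these blocks are horizontal. Crossing this row costs at least $c_0m/16>c_0$, a contradiction.

\medskip\noindent\textbf{Gates.} On each line separating two block rows, let $h$ be $16$ times the indicator of a column provided by (V). In the fourteen inner block rows, interpolate affinely in $v$. In the top block row, keep $h$ independent of $v$ up to the top row of cells, and in that row of cells interpolate affinely in $v$ to the value $1$. Treat the bottom in the same way.

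Then (a) and (b) hold, and $\|h\|_S\leq32$ for all children. The function $h$ vanishes except on vertical strips and on the top and bottom rows of cells. In these two cases we have, respectively,
\[
\kappa_S\leq32\cdot\frac{2(m-2)}{m^2}\leq\frac14\qquad\text{and}\qquad\kappa_S\leq32\cdot\frac4m=\frac12.
\]
So this is a $1$-tile system. By Lemmas \ref{lem:main} and \ref{lem:chart}, $(\R^2,\theta,\mu)$ satisfies the $1$-Poincar\'e inequality and has analytic dimension one.

\medskip\noindent\textbf{Other dimensions.} The case $k=n$ is Euclidean space, so let $d=n-k\geq1$. Write points of $\R^n$ as $(u,y_1,\dots,y_d,w)$ with $w\in\R^{k-1}$. Using the planar metric $\theta$, define
\[
\theta_n(x,x')=\max\Big\{|w-w'|,\ \max_j\theta\big((u,y_j),(u',y_j')\big)\Big\},\qquad\mu_n=du\times\nu^d\times dw.
\]
This is a proper metric inducing the usual topology. Given $x$ and $r$, let $I=(u-r,u+r)$, and let $J_j$ be the interval given by Lemma \ref{lem:metric}(iv) at $(u,y_j)$. The set
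\[
W=I\times J_1\times\dots\times J_d\times B(w,r)
\]
satisfies $B(x,r)\subset W\subset B(x,Cr)$. Since $r\nu(J_j)\approx\mu(B((u,y_j),r))$, the measure $\mu_n$ is doubling.

Let $f$ be $\theta_n$-Lipschitz, and put $Df=(\partial_uf,\nabla_wf)$. On $W$, let $E_j$ average over $(u,y_j)\in I\times J_j$, and let $E_0$ average over $w$. By Lemma \ref{lem:metric}(iii), the restriction of $f$ to each $(u,y_j)$-plane is $\theta$-Lipschitz. Apply \eqref{eq:mainPI} in these planes, or the Euclidean Poincar\'e inequality if $j=0$, and integrate over the other variables. For every $p\geq1$ we get
\[
\|f-E_jf\|_{L^p(W)}\lesssim r\|Df\|_{L^p(B(x,\Lambda' r))},\qquad 0\leq j\leq d.
\]
Each $E_j$ is a contraction on $L^p(W)$, and $E_0E_1\cdots E_df=f_W$. Hence
\[
\|f-f_W\|_{L^p(W)}\leq\sum_{j=0}^d\|f-E_jf\|_{L^p(W)}.
\]
So \eqref{eq:PID} holds for every $p\geq 1$, and Lemma \ref{lem:chart} applies with $\phi=(u,w)$.

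\subsection{Proof of Theorem \ref{thm:plane}: quasisymmetric uniformization}
We use a criterion of Bourdon and Kleiner. A compact metric space $Z$ is \emph{approximately self-similar} if every ball of radius $r\leq\operatorname{diam}Z$, rescaled by $1/r$, is uniformly bi-Lipschitz to an open subset of $Z$. For a finite cover $\cS$ and a curve family $\Gamma$, put
\[
\Mod(\Gamma,\cS)=\inf\Big\{\sum_{S\in\cS}\omega(S)^2:\ \omega\geq0,\ \sum_{S\cap\gamma\neq\emptyset}\omega(S)\geq1\text{ for all }\gamma\in\Gamma\Big\}.
\]
A sequence of covers $\cS^i$ is an \emph{approximation} if, for some constant $\kappa$, each member of $\cS^i$ lies between concentric balls of radii $2^{-i}/\kappa$ and $\kappa2^{-i}$, and the inner balls of distinct members are disjoint.

\begin{theorem}[{\cite[\S1.3 and \S3]{BouK}}]\label{thm:BouK}
Let $Z$ be an approximately self-similar metric space homeomorphic to $S^2$, with an approximation $(\cS^i)$. Suppose that, for each small $d_0>0$, the family $\Gamma_0$ of curves of diameter at least $d_0$ satisfies $\sup_i\Mod(\Gamma_0,\cS^i)<\infty$. Then $Z$ is quasisymmetric to the round sphere.
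\end{theorem}

Let $\Sigma$ be the double of $K=[0,1]^2$, with the tiles of Section \ref{sec:planar} and its chain metric $\theta_\Sigma$. This metric singles out the direction $u$, so we first replace it by a symmetric one.

\medskip\noindent\textbf{A symmetric metric.} Let $\sigma$ be Lebesgue measure in the coordinates $(u,y)$ on both halves of $\Sigma$. The measure estimates in Lemmas \ref{lem:metric} and \ref{lem:folded} do not use (T4), so $\sigma$ is doubling for $\theta_\Sigma$. As $\Sigma$ is connected, there are $\alpha>0$ and a metric $\rho$, quasisymmetric to $\theta_\Sigma$, such that
\[
\rho(x,x')\approx\sigma\big(B_{\theta_\Sigma}(x,\theta_\Sigma(x,x'))\big)^\alpha;
\]
see \cite[Chapter 14]{He}. Let $\cS_\delta$ be the cover of $\Sigma$ by the maximal tiles with $\sigma(T)\leq\delta$. By Lemma \ref{lem:metric}(ii) and (iv), the covers $\cS_\delta$ with $\delta^\alpha=2^{-i}$ form an approximation of $(\Sigma,\rho)$.

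The space $(\Sigma,\rho)$ is approximately self-similar. To see this, let $T\subset K$ have generation $k$. Consider the configuration consisting of $T$, the $k$-tiles of $K$ that meet $T$, and their intersections with $\partial K$. By Lemma \ref{lem:neighbors}, there are finitely many configurations up to diagonal affine maps. Fix one representative of each. The affine map onto the representative takes tiles to tiles and lifts to the doubles.

Let $x$ lie over $T$. By Lemma \ref{lem:metric}(i), chains from $x$ of length less than $c\ell(T)$ stay in the doubled configuration, and the same holds in the representative. So the lifted map takes $B_{\theta_\Sigma}(x,c\ell(T)/4)$ onto a ball by a $\theta_\Sigma$-similarity, and it multiplies $\sigma$ by a constant. On $B_{\theta_\Sigma}(x,c\ell(T)/12)$ it therefore multiplies $\rho$ by $\sigma(T)^{-\alpha}$, up to uniform constants. Each $\rho$-ball of small radius $r$ lies in such a ball with $\sigma(T)^\alpha\approx r$. This proves the claim.

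\medskip\noindent\textbf{Crossing the square.} Restrict $\cS_\delta$ to $K$. This cover is invariant under the symmetries of the square. So the left-right crossings and the top-bottom crossings of $K$ have the same modulus $\mathfrak m$. We claim that $\mathfrak m\leq1$.

Let $\omega$ be optimal for the left-right crossings. Identify a curve with the indicator function of the set of tiles it meets. By Lagrange multipliers, $\omega$ is a non-negative combination of left-right crossings of $\omega$-length exactly $1$. Pairing with $\omega$ shows that the coefficients sum to $\mathfrak m$. Each top-bottom crossing shares a tile with each left-right crossing, so $\omega/\mathfrak m$ is admissible for the top-bottom crossings. Thus $\mathfrak m\leq\mathfrak m/\mathfrak m^2$, as claimed.

\medskip\noindent\textbf{Leaving a grid.} A \emph{grid} is a rectangle in $\Sigma$ which is divided into tiles by horizontal and vertical lines, after unfolding along $\partial K$ if necessary. Call a curve family \emph{tame} if its modulus for $\cS_\delta$ is bounded independently of $\delta$. Finite unions of tame families are tame.

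Suppose that a grid $R$ has a single row, with tiles $R_1,\dots,R_N$. Then the curves in $R$ joining its top to its bottom form a tame family. Indeed, fold $R$ onto $K$ by mapping the $R_i$ affinely onto $K$ with alternating horizontal orientation. The curves become top-bottom crossings of $K$. For small $\delta$, pull back the cover $\cS_{\delta'}$ of $K$, where $\delta'=\delta/\max_i\sigma(R_i)$. The result consists of tiles and refines $\cS_\delta$ on $R$. The number of its pieces in each tile of $\cS_\delta$ is bounded in terms of $R$ only. Pull back an optimal function from $K$ and sum its values within each tile of $\cS_\delta$. This gives an admissible function of bounded mass. The same argument applies to grids with a single column.

Now let $R$ be any grid, and let $E$ be a compact subset of its interior. Cells meeting the boundary of a tile are uncut. So, along each side of $R$, the descendants of a fixed depth form a grid with a single row or column. If the depth is large, these four thin grids miss $E$. Every curve from $E$ to $\partial R$ contains a subcurve crossing one of them. Hence these curves form a tame family.

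\medskip\noindent\textbf{Long curves.} Fix $d_0>0$, and divide $\Sigma$ into finitely many tiles of $\rho$-diameter less than $d_0/4$. Let $z$ be a point which is not a vertex of any of them. We claim that $z$ is interior to a grid of diameter less than $d_0/2$.

This is clear if $z$ is interior to one of the tiles. Otherwise $z$ is interior to a side of each of two tiles. Since all sides are $m$-adic, we can pass to descendants of the two tiles which have the same small length along the common side. Those containing $z$ form a $1\times2$ or $2\times2$ grid, as required.

Remove from $\Sigma$ small disjoint open neighborhoods of the vertices. The remainder is covered by finitely many compact sets, each interior to one of these grids. A curve of diameter at least $d_0$ meets one of these compact sets and leaves the corresponding grid. So $\Gamma_0$ is tame, and Theorem \ref{thm:BouK} shows that $(\Sigma,\theta_\Sigma)$ is quasisymmetric to $S^2$.

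\medskip\noindent\textbf{Conclusion.} One half of $\Sigma$ is $K$ with its intrinsic chain metric, and it embeds quasisymmetrically in the Euclidean plane. Each $T_{-i}$, with its intrinsic chain metric, is similar to $K$. By Lemma \ref{lem:metric}(v), the spaces $(T_{-i},\theta)$ therefore embed in the Euclidean plane with a common distortion function. Normalize the embeddings at two points and apply the Arzel\`a--Ascoli theorem. The limit is a quasisymmetric embedding of $(\R^2,\theta)$ in the Euclidean plane. It is proper, and it is open by invariance of domain, so it is onto. This completes the proof of Theorem \ref{thm:plane}. \qed

\subsection{Proof of Theorem \ref{thm:diffusion}}
In the space of Theorem \ref{thm:plane}, let $D=(\partial_u,\nabla_w)$. For the second claim, use the space $\R^n$ of Theorem \ref{thm:loewner} with $p=2$, and let $D=\partial_u$ and $k=1$. The choice $p=2$ is allowed when $Q<2n-1$. On compactly supported Lipschitz functions, put
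\[
\mathcal E(f,g)=\int Df\cdot Dg\,d\mu.
\]
This form is closable in $L^2(\mu)$, by integration by parts along the coordinate lines of $(u,w)$. Its closure is a strongly local regular Dirichlet form with energy measures $Df\cdot Dg\,d\mu$.

Inequality \eqref{eq:PID} with $p=2$ extends to the closure and is the Poincar\'e inequality with time scale $r^2$. Lipschitz cutoff functions give the matching upper capacity bound. The parabolic Harnack inequality and the heat kernel estimates follow from \cite[Theorem 1.1]{EB}; for this time scale they go back to \cite{St}. The off-diagonal lower bound uses the usual chaining along geodesics.

By \cite{Hi}, the martingale dimension is the largest essential rank of the matrices $(Df_i\cdot Df_l)_{i,l}$ over finite families of functions in the domain. This rank is at most $k$, because $Df$ takes values in $\R^k$. Localized coordinate functions $(u,w)$ show that it equals $k$. \qed

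\section{Rerouting of flux}\label{sec:flux}

It remains to prove Lemma \ref{lem:main}. Fix a $p$-tile system and a $\theta$-Lipschitz function $f$ on $P$, with Lipschitz constant $L_f$. All tiles and boxes below are contained in $P$. Write $g=\partial_uf$.

\subsection{The flux estimate}
Fix $j$. For a tile $T$, let $F^+$ and $F^-$ be its upper and lower faces normal to $y_j$. For a $j$-weight $\psi$ on $T$, define
\[
\Phi_T(\psi)=\int_{F^+}f\psi-\int_{F^-}f\psi-\int_Tf\,\partial_j\psi\,d\mu.
\]
If $f$ were smooth in $v_j$, this would equal $\int_T\psi\,\partial_jf\,d\mu$. The definition itself needs only the continuity of $f$. Put
\[
W_T(\psi)=\|\psi\|_T\,\frac{\ell(T)}{a_j(T)}\,\mu(T)^{1/q}.
\]

\begin{lemma}\label{lem:flux}
For every tile $T$ and every $j$-weight $\psi$ on $T$,
\[
|\Phi_T(\psi)|\leq2(A+1)\,W_T(\psi)\,\|g\|_{L^p(T)}.
\]
\end{lemma}

\begin{proof}
Say that a pair $(\alpha,\beta)$ of non-negative numbers is \emph{valid} if
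\[
|\Phi_T(\psi)|\leq W_T(\psi)\big(\alpha\|g\|_{L^p(T)}+\beta\mu(T)^{1/p}\big)
\]
for all tiles $T$ and all $j$-weights $\psi$ on $T$.

\medskip\noindent\textbf{A crude bound.} Adding a constant to $f$ does not change $\Phi_T(\psi)$. The $\theta$-diameter of $T$ is at most $\ell(T)$, so we may assume that $|f|\leq L_f\ell(T)$ on $T$. Each of the faces $F^\pm$ has measure $\mu(T)/a_j(T)$. Hence $(0,2L_f)$ is valid.

\medskip\noindent\textbf{Rerouting.} Let $h$ be the function from (T4). Then $\psi h$ is a $j$-weight on each child $S$. Along almost every line in the direction $y_j$, the function $f\psi h$ is continuous, and $h=1$ at both ends. So the interior face terms cancel when we sum over the children, and
\[
\Phi_T(\psi)-\sum_S\Phi_S(\psi h)=\int_Tf\,\partial_j\big(\psi(h-1)\big)\,d\mu.
\]
Write $I=[u_0,u_1]$ and define
\[
G(u,v)=\int_{u_0}^u\partial_j\big(\psi(h-1)\big)(s,v)\,ds.
\]
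The weight $\psi$ is independent of $u$, and $h-1$ has mean zero on horizontal segments. Therefore $G(u_0,v)=G(u_1,v)=0$ for almost every $v$. Integrating by parts along horizontal segments gives
\begin{equation}\label{eq:reroute}
\Phi_T(\psi)=\sum_S\Phi_S(\psi h)-\int_TG\,g\,d\mu.
\end{equation}

\medskip\noindent\textbf{Contraction.} By (T4), $|G|\leq(A+1)\|\psi\|_T\,\ell(T)/a_j(T)$. So the last term in \eqref{eq:reroute} is at most $(A+1)W_T(\psi)\|g\|_{L^p(T)}$ in absolute value. Since $\|\psi h\|_S\leq\|\psi\|_T\|h\|_S$, we also have
\[
W_S(\psi h)\leq\kappa_S\Big(\frac{\mu(S)}{\mu(T)}\Big)^{1/q}W_T(\psi).
\]
H\"older's inequality and condition (c) now give, for every $\zeta\in L^p(T)$,
\[
\sum_SW_S(\psi h)\|\zeta\|_{L^p(S)}\leq\tfrac12W_T(\psi)\|\zeta\|_{L^p(T)}.
\]
Use this with $\zeta=g$ and with $\zeta=1$ in \eqref{eq:reroute}. We find that if $(\alpha,\beta)$ is valid, then so is $(\alpha/2+A+1,\beta/2)$. Iterating from $(0,2L_f)$ and passing to the limit shows that $(2(A+1),0)$ is valid.
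\end{proof}

\subsection{Comparison of means}

\begin{lemma}\label{lem:means}
Let $T$ be a tile of generation $k$. Let $R\subset T^*$ be a box whose sides are at least $\eta$ times those of $T$. Let $H$ be the smallest box containing $R\cup T$, and let $\widehat T$ be the union of the $k$-tiles whose interiors meet $H$. Then
\[
|f_R-f_T|\leq C(\eta)\,\ell(T)\,\mu(T)^{-1/p}\|g\|_{L^p(\widehat T)}.
\]
\end{lemma}

Note that $\widehat T\subset P\cap\st_k(T)$, and that $\widehat T=T$ if $R\subset T$.

\begin{proof}
We change $R$ into $T$ one side at a time. All intermediate boxes lie in $H$ and have measure comparable to $\mu(T)$.

First replace the $u$-side of $R$ by the $u$-side $I$ of $T$. The resulting change in the mean has the stated bound, by integration of $g$ along horizontal segments in $H$ and H\"older's inequality.

Next, let $R'$ and $R''$ be consecutive boxes which have $u$-side $I$ and differ only in their $y_j$-sides. On the slab $I\times\R^d$ we can write
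\[
\frac{\mathbf 1_{R'}}{\mu(R')}-\frac{\mathbf 1_{R''}}{\mu(R'')}=\partial_j\psi,
\]
where $\psi$ is independent of $u$, is Lipschitz in $v_j$ and vanishes outside $H$. The $u$-sides of $k$-tiles are dyadic and no longer than $I$, so the slab is a union of $k$-tiles. Those contained in $\widehat T$ are bounded in number and have sides comparable to those of $T$. On each such tile $S$ we have $\|\psi\|_S\lesssim a_j(T)/\mu(T)$, and hence $W_S(\psi)\lesssim\ell(T)\mu(T)^{-1/p}$. When we sum over them, the face terms cancel, and
\[
f_{R'}-f_{R''}=-\sum_S\Phi_S(\psi).
\]
Lemma \ref{lem:flux} completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}
\textbf{Faces.} For a face normal to $u$, \eqref{eq:trace} follows by integration along horizontal segments. For the upper face $F^+$ normal to $y_j$, take $\psi=(v_j-\min_Tv_j)/\mu(T)$. Then $\Phi_T(\psi)=f_{F^+}-f_T$, and Lemma \ref{lem:flux} applies. The lower face is treated in the same way.

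\medskip\noindent\textbf{Tiles.} Let $S$ be a tile. Let $f_i$ be the function on $S$ which equals $f_{S'}$ on each tile $S'$ obtained from $S$ by $i$ subdivisions. Then $\ell(S')\leq2^{-i}\ell(S)$, and $f_i\to f$ uniformly. Lemma \ref{lem:means}, applied to each $S'$ and its children, gives
\[
\|f_{i+1}-f_i\|_{L^p(S)}\lesssim2^{-i}\ell(S)\|g\|_{L^p(S)}.
\]
Summing over $i$, we obtain
\begin{equation}\label{eq:tilePI}
\|f-f_S\|_{L^p(S)}\lesssim\ell(S)\|g\|_{L^p(S)}.
\end{equation}

\medskip\noindent\textbf{Balls.} If $P$ is a tile and $r\geq c\ell(P)$, then \eqref{eq:mainPI} follows from \eqref{eq:tilePI} with $S=P$. Otherwise choose a tile $T\subset P$ containing $x$ with $r\leq c\ell(T)\lesssim r$, and let $k$ be its generation. By Lemma \ref{lem:metric}(i), the set $B(x,r)\cap P$ is covered by the $k$-tiles $S\subset P$ which meet $T$. These are bounded in number, and they all lie in $B(x,\Lambda r)$ for a fixed $\Lambda$.

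For each such $S$, the box $R=S\cap T^*$ has sides comparable to those of $S$ and of $T$. Lemma \ref{lem:means}, applied to the pairs $(S,R)$ and $(T,R)$, yields
\[
|f_S-f_T|\lesssim r\,\mu(T)^{-1/p}\|g\|_{L^p(B(x,\Lambda r)\cap P)}.
\]
Together with \eqref{eq:tilePI} and $\mu(S)\approx\mu(T)$, this proves \eqref{eq:mainPI} with $a=f_T$. \qed

\begin{thebibliography}{99}

\bibitem{AEB} R. Anttila and S. Eriksson-Bique, \emph{Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension}, arXiv:2604.19600 (2026).

\bibitem{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002), 127--183.

\bibitem{BouK} M. Bourdon and B. Kleiner, \emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups}, Groups Geom. Dyn. 7 (2013), 39--107.

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings}, Proc. Amer. Math. Soc. 127 (1999), 2315--2324.

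\bibitem{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, \emph{Finite subdivision rules}, Conform. Geom. Dyn. 5 (2001), 153--196.

\bibitem{Ca} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 495--548.

\bibitem{Ch} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999), 428--517.

\bibitem{CEB} J. Cheeger and S. Eriksson-Bique, \emph{Thin Loewner carpets and their quasisymmetric embeddings in $S^2$}, Comm. Pure Appl. Math. 76 (2023), 225--304.

\bibitem{CK} J. Cheeger and B. Kleiner, \emph{Inverse limit spaces satisfying a Poincar\'e inequality}, Anal. Geom. Metr. Spaces 3 (2015), 15--39.

\bibitem{CM} A. Chen and M. Murugan, \emph{Bounding martingale dimension by spectral dimension}, arXiv:2610.39312 (2026).

\bibitem{DEB} G. C. David and S. Eriksson-Bique, \emph{Analytically one-dimensional planes and the combinatorial Loewner property}, preprint (2024).

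\bibitem{DK} G. C. David and B. Kleiner, \emph{Rectifiability of planes and Alberti representations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019), 723--756.

\bibitem{EB} S. Eriksson-Bique, \emph{On the resistance conjecture}, arXiv:2602.05477 (2026).

\bibitem{EBM} S. Eriksson-Bique and M. Murugan, \emph{Martingale and analytic dimensions}, arXiv:2609.38583 (2026).

\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, New York, 2001.

\bibitem{HK} J. Heinonen and P. Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry}, Acta Math. 181 (1998), 1--61.

\bibitem{HKST} J. Heinonen, P. Koskela, N. Shanmugalingam and J. T. Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.

\bibitem{Hi} M. Hino, \emph{Energy measures and indices of Dirichlet forms, with applications to derivatives on some fractals}, Proc. Lond. Math. Soc. 100 (2010), 269--302.

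\bibitem{Ke} S. Keith, \emph{Modulus and the Poincar\'e inequality on metric measure spaces}, Math. Z. 245 (2003), 255--292.

\bibitem{Ki} J. Kigami, \emph{Geometry and analysis of metric spaces via weighted partitions}, Lecture Notes in Math. 2265, Springer, 2020.

\bibitem{KS} B. Kleiner and A. Schioppa, \emph{PI spaces with analytic dimension 1 and arbitrary topological dimension}, Indiana Univ. Math. J. 66 (2017), 495--546.

\bibitem{La} T. J. Laakso, \emph{Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality}, Geom. Funct. Anal. 10 (2000), 111--123.

\bibitem{LLR} E. Le Donne, S. Li and T. Rajala, \emph{Ahlfors-regular distances on the Heisenberg group without biLipschitz pieces}, Proc. Lond. Math. Soc. 115 (2017), 348--380.

\bibitem{Se} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996), 155--295.

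\bibitem{St} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces. III. The parabolic Harnack inequality}, J. Math. Pures Appl. 75 (1996), 273--297.

\end{thebibliography}

\end{document}
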